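\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Kb{\overline{K}}
\newcommand\la{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\et{\textup{\'et}}
\newcommand\cris{\mathrm{cris}}
\newcommand\perf{\mathrm{perf}}
\newcommand\Shaf{\mathrm{Shaf}}
\newcommand\Isoc{\mathrm{Isoc}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Br{\mathrm{Br}}
\newcommand\End{\mathrm{End}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\OO{\mathrm{O}}
\newcommand\GSpin{\mathrm{GSpin}}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
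\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[Shafarevich conjecture for K3 surfaces in characteristic $p$]{On the Shafarevich conjecture for K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a finitely generated field of characteristic $0$, only finitely many K3 surfaces have $\ell$-adic cohomology unramified over a given base, by work of Andr\'e, She and Takamatsu. We determine what replaces this theorem over an arbitrary finitely generated field of characteristic $p\geq 5$, assuming tame ramification if $p\leq 19$. With no condition on degree, height or monodromy, finiteness holds up to Frobenius twists and $p$-primary derived isogenies. We also give a necessary and sufficient condition, in terms of the Galois action on flat cohomology, for Frobenius twists alone to suffice. As an application, we find K3 surfaces of Picard number one and unbounded degree, over one field, which all have the same $\ell$-adic Galois representations.
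\end{abstract}

\maketitle

\section{Introduction}

Faltings proved that a number field carries only finitely many polarized abelian varieties of given dimension and degree with good reduction outside a given finite set (\cite{Fal83}). For K3 surfaces, the corresponding statement is due to Andr\'e in fixed degree (\cite{And96}) and to She in all degrees at once (\cite{She17}). Takamatsu then replaced good reduction by unramifiedness of cohomology, and allowed any finitely generated field of characteristic $0$ (\cite[Theorem 1.0.1]{Tak20}).

This paper treats the remaining finitely generated fields. Throughout, $K$ is an infinite field which is finitely generated over $\F_p$, with $p\geq5$, and $G_K$ is the automorphism group of an algebraic closure $\Kb$ over $K$. Let $R$ be a normal domain of finite type over $\F_p$ with fraction field $K$, and let $\ell\neq p$ be a prime. We put
\[
\Shaf(K,R)\coloneqq\left\{X\left|
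\begin{array}{l}
X\colon\textup{K3 surface over }K,\\
H^2_{\et}(X_{\Kb},\Q_\ell)\textup{ is tame, and unramified}\\
\textup{at each height $1$ prime of }R
\end{array}\right.\right\}/K\textup{-isom}.
\]
Here tame means tamely ramified at all divisorial valuations of $K$. This is automatic for $p\geq23$ (Lemma \ref{tame}).

The set $\Shaf(K,R)$ is usually infinite, since together with $X$ it contains each \emph{Frobenius twist} $X^{(k)}$, the base change of $X$ by $a\mapsto a^{p^k}$. A second source of new surfaces is provided by \emph{derived isogenies}, that is, compositions of the correspondences induced by equivalences of twisted derived categories (\cite{BY23}). We call a derived isogeny \emph{$p$-primary} if it is an isomorphism on $H^2_{\et}(-,\Z_\ell)$ for all $\ell\neq p$. Our first theorem says that there is no third source.

\begin{theorem}\label{mainA}
There are finitely many $X_1,\dots,X_r\in\Shaf(K,R)$ with the following property. For each $X\in\Shaf(K,R)$, there exist $i$ and $a,b\geq0$ such that $X^{(a)}$ and $X_i^{(b)}$ are related over $\Kb$ by a $p$-primary derived isogeny.
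\end{theorem}

Our second theorem decides when the isogenies can be dropped. Let $V(X)$ be the $F$-isocrystal $H^2_{\cris}(X)(1)\otimes\Q$ over $K$ (see Section \ref{isoc}). Every $F$-isocrystal $M$ over $K$ has a slope zero part $M_0$, which is a $p$-adic representation of $G_K$. For $M=V(X)$, this is the quadratic space $H^2_{\mathrm{fl}}(X_{\Kb},\Q_p(1))$.

\begin{definition}\label{exc}
A subspace of $V(X)_0$ \emph{comes from a summand} if it equals $S_0$ for a direct summand $S$ of $V(X_E)$, for some finite extension $E/K$. A K3 surface $X$ over $K$ is \emph{exceptional} if it is supersingular, or if $V(X)_0$ has a totally isotropic subspace which is stable under an open subgroup of $G_K$ and does not come from a summand.
\end{definition}

\begin{theorem}\label{mainB}\leavevmode
\begin{enumerate}
\item There are finitely many $X_1,\dots,X_r\in\Shaf(K,R)$ such that each non-exceptional member of $\Shaf(K,R)$ is isomorphic over $K$ to $X_i^{(k)}$ for some $i$ and some $k\geq0$.
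\item Let $X$ be an exceptional K3 surface over $K$. Then there are a finite extension $E/K$ and K3 surfaces $Y_1,Y_2,\dots$ over $E$ such that
\[
H^2_{\et}(Y_{i,\Kb},\Q_\ell)\simeq H^2_{\et}(X_{\Kb},\Q_\ell)
\]
as $G_E$-modules for all $\ell\neq p$, and $Y_i^{(a)}\not\simeq Y_j^{(b)}$ over $\Kb$ whenever $i\neq j$ and $a,b\geq0$.
\end{enumerate}
\end{theorem}

The criterion can often be checked on the Brauer group. Write $h$ for the height of $X$ and $\rho$ for its geometric Picard number.

\begin{corollary}[Corollaries \ref{corpos} and \ref{corneg}]\label{introcor}
Let $X$ be a K3 surface of finite height over $K$.
\begin{enumerate}
\item If the rational Tate module $V_p\Br(X_{\Kb})$ is zero, or has dimension at least $2$ and is irreducible under every open subgroup of $G_K$, then $X$ is not exceptional.
\item If $\rho=21-2h$, then $X$ is exceptional, and the $Y_i$ can be chosen with Picard lattices of rank $\rho$ and unbounded discriminant.
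\end{enumerate}
\end{corollary}

For $h=10$, the second statement shows that finiteness up to Frobenius twists fails already in Picard number one.

\begin{remark}\label{introrem}
We compare our results with earlier work. For abelian varieties over $K$, Zarhin proved the finiteness of each prime-to-$p$ isogeny class (\cite{Zar14}), and de Jong proved the isogeny theorem at $p$ (\cite{dJ98}). We use both. The closest result to Theorem \ref{mainA} that we know is due to Bakker, Shankar and Tsimerman (\cite{BST}). Over a curve over a finite field, they prove finiteness up to $p$-power isogeny for principally polarized abelian schemes, and, for large $p$, finiteness up to $p$-power Hecke correspondences for generically ordinary maps to a fixed Shimura variety. Theorem \ref{mainA} covers all heights and all polarization degrees, and Theorem \ref{mainB} describes what happens inside one $p$-power isogeny class. Corollary \ref{introcor} (2) is caused by divisible Galois-invariant $p$-primary Brauer classes, which D'Addezio had observed on abelian varieties (\cite{DAd24}).

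Our results have clear limits. They exclude $p=2,3$, and they are not effective. They also rest on the Kuga--Satake construction, so they say nothing about the main open form of the Shafarevich conjecture, which concerns varieties such as general hypersurfaces over number fields.
\end{remark}

The proof runs as follows. We keep the uniform Kuga--Satake construction of She, in the form given by Takamatsu, and reduce it modulo $p$. It shows that only finitely many quadratic $F$-isocrystals $V(X)$ occur. By the Hodge--Newton decomposition, the crystalline lattice of $X$ is described by an integer and a self-dual Galois-stable lattice in $V(X)_0$. Frobenius twisting changes only the integer. We prove that the lattice determines $X$ up to Frobenius twists and a finite ambiguity (Proposition \ref{key}). Conversely, theorems of Bragg and Yang imply that every such lattice occurs (Proposition \ref{realize}). What remains is to count lattices modulo isometries of $V(X)$. For this we use a semisimplicity theorem of D'Addezio, and a limit argument modelled on Tate's proof of the isogeny theorem.

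Section 2 concerns crystalline cohomology and derived isogenies. Section 3 sets up the Kuga--Satake construction, and Section 4 counts lattices. The main theorems are proved in Section 5, and the corollaries in Section 6.

\section{K3 surfaces and their cohomology}

\subsection{Ramification}

\begin{lemma}\label{tame}
The set $\Shaf(K,R)$ does not depend on $\ell$, and the tameness condition is automatic if $p\geq23$. For each $N$, there is a finite extension $K'/K$ such that $G_{K'}$ acts trivially on $H^2_{\et}(X_{\Kb},\Z/2^N(1))$ for all $X\in\Shaf(K,R)$.
\end{lemma}

\begin{proof}
Unramifiedness is independent of $\ell$ by \cite[Lemma 5.0.1]{Tak20}. At a divisorial valuation, wild inertia acts through a finite $p$-group, with traces which are integers independent of $\ell$ (\cite[Proposition 4.2]{Vid04}). Hence tameness is independent of $\ell$. An element acting with order $p$ has all primitive $p$-th roots of unity as eigenvalues, and it fixes an ample class. This forces $p-1\leq21$.

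For the last claim, shrink $\mathrm{Spec}\,R$ until it is smooth. By purity, our representations become local systems on it. After an alteration, we may assume that it is the complement of a strict normal crossings divisor in a smooth projective variety. Its tame fundamental group is then topologically finitely generated, by the case of curves and the Lefschetz theorem of \cite{EK16}. So this group has only finitely many continuous homomorphisms to $\GL_{22}(\Z/2^N)$, and we intersect their kernels.
\end{proof}

\subsection{Isocrystals and lattices}\label{isoc}

Let $\Isoc(K)$ be the direct limit of the $\Q_p$-linear categories of convergent $F$-isocrystals on the smooth affine $\F_p$-schemes with function field $K$. Put $W=W(\Kb)$. An object $M$ has a fiber $M(\Kb)$, which is a $W[1/p]$-vector space with commuting semilinear actions of a Frobenius $\varphi$ and of $G_K$. We define
\[
M_0\coloneqq M(\Kb)^{\varphi=1}.
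\]
The functor $M\mapsto M_0$ is exact, and it is fully faithful on objects of pure slope $0$ (\cite{Cre87}). If $M$ is \emph{quadratic}, that is, equipped with a perfect symmetric pairing, we write $\OO(M)$ for its group of isometries.

As $E$ runs over the finite extensions of $K$, the algebras $\End(M_E)$ have bounded dimension. We call $M$ \emph{saturated} if they all equal $\End(M)$. Every object becomes saturated over a finite extension.

Suppose that $M$ is quadratic, and that its non-zero slopes are $-1/h$ and $1/h$, each of multiplicity $h$. Write $M(\Kb)=M_-\oplus(M_0\otimes W)\oplus M_+$ for the slope decomposition. A self-dual $W$-lattice in $M(\Kb)$ is \emph{admissible} if the non-zero Hodge slopes of $\varphi$ on it are $-1$ and $1$, each of multiplicity one.

\begin{lemma}\label{HN}
The admissible lattices are exactly the sums
\[
\cM=\cM_-\oplus(\cM_0\otimes_{\Z_p}W)\oplus\cM_+,
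\]
where $\cM_0\subset M_0$ is a self-dual $\Z_p$-lattice, $\cM_-\subset M_-$ is a $\varphi^{-1}$-stable lattice, and $\cM_+$ is dual to $\cM_-$. Two admissible lattices with the same $\cM_0$ differ by a power of $\varphi$.
\end{lemma}

\begin{proof}
The break points of the Newton polygon lie on the Hodge polygon, so the first claim is the Hodge--Newton decomposition (\cite[Theorem 1.6.1]{Kat79}). Choose a non-zero $e\in M_-$ with $\varphi^{-h}e=pe$, and put
\[
v\Bigl(\sum_{i=0}^{h-1}a_i\varphi^{-i}e\Bigr)\coloneqq\min_i\bigl(h\cdot\mathrm{ord}_p(a_i)+i\bigr).
\]
The operator $\varphi^{-1}$ raises $v$ by one. If $k$ is the minimum of $v$ on $\cM_-$, then $v$ takes every value $\geq k$ on $\cM_-$, so $\cM_-=\{v\geq k\}$. These lattices form one $\varphi^{\Z}$-orbit.
\end{proof}

Let $X$ be a K3 surface over $K$. Spread it out to a smooth proper family $f$, and put $V(X)\coloneqq R^2f_{\cris*}\mathcal{O}(1)\otimes\Q$. As in \cite{Tak20}, all pairings are minus the cup product. If $X$ has finite height $h$, then $V(X)$ has the slopes considered above, and
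\[
\cV(X)\coloneqq H^2_{\cris}(X_{\Kb}/W)(1)
\]
is a $G_K$-stable admissible lattice. Moreover, $\cV(X)_0=H^2_{\mathrm{fl}}(X_{\Kb},\Z_p(1))$, and there is an exact sequence
\begin{equation}\label{kummer}
0\to\Pic(X_{\Kb})\otimes\Z_p\to\cV(X)_0\to T_p\Br(X_{\Kb})\to0
\end{equation}
(\cite[II.5 and II.7.2]{Ill79}).

\begin{remark}\label{frob}
The Frobenius structure is an isometry $V(X^{(1)})\simeq V(X)$ in $\Isoc(K)$. It carries $\cV(X^{(1)})$ onto $\varphi\cV(X)$, and hence $\cV(X^{(1)})_0$ onto $\cV(X)_0$. Also, the relative Frobenius identifies the $G_K$-modules $H^2_{\et}(X_{\Kb},\Z_\ell)$ and $H^2_{\et}(X^{(1)}_{\Kb},\Z_\ell)$.
\end{remark}

\subsection{Derived isogenies}

A derived isogeny induces isometries on rational $\ell$-adic and crystalline cohomology. We use the following cases of the existence theorem and the Torelli theorem of Bragg and Yang. They require $p\geq5$.

\begin{theorem}[{\cite[Section 1]{BY23}}]\label{BY}
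Let $X$ be a K3 surface over $\Kb$.
\begin{enumerate}
\item Let $\mathcal{H}\subset H^2_{\cris}(X/W)[1/p]$ be a lattice which is a K3 crystal, and whose part of slope $<1$ equals that of $H^2_{\cris}(X/W)$. Then there are a K3 surface $Y$ and a $p$-primary derived isogeny from $Y$ to $X$ which carries $H^2_{\cris}(Y/W)$ onto $\mathcal{H}$.
\item A derived isogeny which preserves all integral $\ell$-adic and crystalline lattices, and sends an ample class to an ample class, acts on cohomology as an isomorphism of surfaces does.
\end{enumerate}
\end{theorem}

\begin{prop}\label{realize}
Let $X$ be a K3 surface of finite height over $K$, and assume that $G_K$ acts trivially on $\Pic(X_{\Kb})$. Let $\cN\subset V(X)_0$ be a $G_K$-stable self-dual lattice. Then there are a K3 surface $Y$ over $K$ and an integer $m\geq0$ with the following properties.
\begin{enumerate}
\item Over $\Kb$, there is a $p$-primary derived isogeny from $Y$ to $X^{(m)}$.
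\item $H^2_{\et}(Y_{\Kb},\Z_\ell)\simeq H^2_{\et}(X_{\Kb},\Z_\ell)$ as $G_K$-modules, for all $\ell\neq p$.
\item Over a finite extension of $K$, there is an isometry $V(Y)\simeq V(X)$ which carries $\cV(Y)_0$ onto $\cN$ and $\Pic(Y_{\Kb})_\Q$ onto $\Pic(X_{\Kb})_\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Replace the middle summand of $\cV(X)$ by $\cN\otimes W$. By Lemma \ref{HN}, the result is a $G_K$-stable admissible lattice $\cV'$. Theorem \ref{BY} (1) gives a K3 surface $Y'$ over $\Kb$ and a $p$-primary derived isogeny $f$ from $Y'$ to $X_{\Kb}$ with $f_*\cV(Y')=\cV'$.

For $\sigma\in G_K$, consider the derived isogeny $f^{-1}\circ{}^\sigma\!f$ from ${}^\sigma Y'$ to $Y'$. It preserves all integral lattices. For every $\xi\in\Pic(Y')$, it sends ${}^\sigma\xi$ to $\xi$, because $f_*\xi\in\Pic(X_{\Kb})_\Q$ is fixed by $\sigma$. By Theorem \ref{BY} (2), it is induced by an isomorphism $c_\sigma$.

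Automorphisms of a K3 surface act faithfully on $\ell$-adic cohomology (\cite[Theorem 1.4]{Keu16}). Hence the $c_\sigma$ are unique, and they satisfy the cocycle condition. This descent datum is continuous, since $Y'$ and $f$ are defined over a finite extension of $K$. It preserves an ample class, so it is effective. Thus $Y'$ descends to the perfect closure $K^{\perf}$, in such a way that $f_*$ is Galois equivariant.

For large $m$, the twist $Y\coloneqq Y'^{(m)}$ is defined over $K$. Finally, $f$ is an algebraic correspondence, so it induces a morphism of $F$-isocrystals over any field of definition. All three properties now follow from Remark \ref{frob}.
\end{proof}

\section{The uniform Kuga--Satake construction}

\subsection{Preparation}

We take the following notation from \cite[Sections 2 and 3]{Tak20}. Let $\la_d=v_d^\perp\subset\la_{K3}$ be the primitive K3 lattice of degree $2d$, and put $\la=\mathbb{E}_8^3\oplus\mathbb{H}^2$. Fix a primitive embedding $\la_d\subset\la$ for each $d$. Its complement $\Lambda_d$ is positive definite of discriminant $2d$. Fix a large power $n$ of $2$. Let $D_d(n)$ and $D(n)$ be the images, in the adelic special orthogonal groups of $\la_d$ and $\la$, of the principal level $n$ subgroups of $\GSpin$.

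Since $\la$ is unimodular, the Shimura varieties for $\GSpin_\la$ and $\SO_\la$ at these levels have smooth integral canonical models at $p$. Let $\widetilde\cS$ and $\cS$ be their special fibers over $\F_p$. Let $\mathsf{M}_d$ be the moduli scheme over $\F_p$ of primitively polarized K3 surfaces of degree $2d$ and finite height, with an orientation and a $D_d(n)$-level structure away from $p$.

The next statement collects results of \cite{Kis10}, \cite[Sections 3--7]{MP16} and \cite[Sections 4 and 5]{MP15}. See also \cite{IIK21}. We allow $p\mid d$.

\begin{theorem}\label{KS}\leavevmode
\begin{enumerate}
\item On $\widetilde\cS$, there is a polarized abelian scheme $A$ of dimension $2^{27}$, with a full level $n$ structure and an action of the Clifford algebra $C(\la)$. The induced map to the Siegel moduli space is quasi-finite. The map $\widetilde\cS\to\cS$ is finite \'etale.
\item The lattice $\la$ has self-dual realizations $\la_\ell$ and $\la_{\cris}$ on $\cS$. The non-zero Hodge slopes of $\la_{\cris}$ are $\pm1$, each of multiplicity one. Over $\widetilde\cS$, these realizations are direct summands of $\underline{\End}(H^1(A))$, and
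\[
C(\la_{\cris})\simeq\underline{\End}_{C(\la)}(H^1_{\cris}(A)).
\]
\item There is a quasi-finite morphism $\mathsf{M}_d\to\cS$ over $\F_p$. Over $\mathsf{M}_d$, the constant lattice $\Lambda_d$ maps isometrically to $\la_\ell$ and to $\la_{\cris}$. Its orthogonal complements there are identified with the integral primitive cohomology $P^2(1)$ of the universal K3 surface.
\item Let $(X,\xi)$ be a geometric point of $\mathsf{M}_d$, and let $s$ be a point of $\widetilde\cS$ above its image. The lattice $L(A_s)$ of special endomorphisms contains $\Lambda_d$, and \textup{(3)} identifies $\Lambda_d^\perp\subset L(A_s)$ with $\xi^\perp\subset\Pic(X)$.
\end{enumerate}
\end{theorem}

In characteristic $0$, the map from the $\GSpin$ variety to the $\SO$ variety has a section over a number field (\cite[Section 3.3]{Tak20}). The integral models are smooth and the map between them is finite \'etale, so this section extends. Hence $\widetilde\cS\to\cS$ has a section over a finite field $k_0$.

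Choose $N\geq2$ such that every element of $\SO(\la_{K3,\Z_2})$ congruent to $1$ modulo $2^N$ lifts to an element of $\GSpin(\la_{K3,\Z_2})$ congruent to $1$ modulo $n$. This is possible because $\GSpin\to\SO$ is open on $\Q_2$-points.

\begin{definition}
A K3 surface $X$ over $K$ is \emph{rigidified} if it has finite height, $K$ contains $k_0$, and $G_K$ acts trivially on $H^2_{\et}(X_{\Kb},\Z/2^N(1))$.
\end{definition}

\begin{lemma}\label{level}
Let $X$ be rigidified. Then $G_K$ acts trivially on $\Pic(X_{\Kb})$. For every primitive ample class $\xi$, of degree $2d$ say, the pair $(X,\xi)$ underlies a point of $\mathsf{M}_d(K)$, whose image in $\cS$ lifts to a point $s\in\widetilde\cS(K)$.
\end{lemma}

\begin{proof}
The action on $\Pic(X_{\Kb})$ has finite image and is trivial modulo $4$, so it is trivial. The determinant of the $2$-adic representation is trivial too. Thus $X$ has an orientation, and the $\ell$-adic determinants are trivial for all $\ell\neq p$ (\cite[Section 5]{MP15}).

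For odd $\ell$, the $\ell$-component of $D_d(n)$ is the whole stabilizer of $v_d$ in $\SO(\la_{K3,\Z_\ell})$ (\cite[Proposition 3.1.6]{Tak20}). At $2$, each Galois element lifts to some $z\in\GSpin(\la_{K3,\Z_2})$ with $z\equiv1$ modulo $n$. As $z$ commutes with $v_d$, it lies in the direct summand $C^+(\la_{d,\Z_2})$ of $C^+(\la_{K3,\Z_2})$ (\cite[Lemma 3.1.3]{Tak20}). So the Galois image lies in $D_d(n)$, and a level structure exists over $K$. The section over $k_0$ gives $s$.
\end{proof}

We call any such $s$ a \emph{Kuga--Satake point} of $X$. We write $H(s)$ and $M(s)$ for the objects of $\Isoc(K)$ given by $H^1_{\cris}(A_s)$ and $\la_{\cris}$, and $\cM(s)$ for the admissible lattice of $M(s)$. By Theorem \ref{KS} (3), we have orthogonal decompositions
\begin{equation}\label{prim}
V(X)=P\oplus\Q_p\xi,\qquad M(s)=P\oplus(\Lambda_d\otimes\Q_p),
\end{equation}
whose second summands are trivial objects. The lattices $\cV(X)$ and $\cM(s)$ have the same intersection with $P(\Kb)$.

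\subsection{Semisimplicity and finiteness of isocrystals}

\begin{prop}\label{ss}
Let $X$ be rigidified. Then the direct summands of the objects $V(X)^{\oplus r}$ form a semisimple abelian subcategory of $\Isoc(K)$, and $V(X)_0$ is a semisimple representation of $G_K$.
\end{prop}

\begin{proof}
Take a Kuga--Satake point $s$, and spread $A_s$ out to an abelian scheme with constant slopes. Its overconvergent $F$-isocrystal is semisimple, and so is the graded object of the slope filtration of $H(s)$ (\cite[Theorem 1.1.2 and its proof]{DAd23}). In Tannakian categories of characteristic $0$, semisimplicity passes to tensor constructions and their summands. By \eqref{prim}, $V(X)$ is a summand of $\underline{\End}(H(s))^{\oplus2}$. This proves the second claim. The first follows because overconvergent $F$-isocrystals form a full subcategory of the convergent ones (\cite{Ked04}).
\end{proof}

Below, the word simple refers to this semisimple category.

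\begin{prop}\label{finV}
As $X$ runs over the rigidified members of $\Shaf(K,R)$, the quadratic objects $V(X)$ fall into finitely many isometry classes.
\end{prop}

\begin{proof}
We may assume that $U=\mathrm{Spec}\,R$ is smooth. Take a Kuga--Satake point $s$ of $X$. The $2$-adic representation of $A_s$ takes values in the level $n$ subgroup of $\GSpin(\la_{\Z_2})$. An inertia element at a height $1$ prime of $R$ acts trivially on $\la_2$, so it acts on the Tate module by a scalar $\lambda\equiv1$ modulo $4$. The Weil pairing gives $\lambda^2=1$, and hence $\lambda=1$.

By purity, the representation therefore factors through the maximal pro-$2$ quotient of $\pi_1(U)$. This quotient is finitely generated, since $H^1(U,\Z/2)$ is finite. The argument of \cite[Satz 5]{Fal83} now gives a finite set of closed points of $U$, independent of $X$, whose Frobenius traces determine the semisimplification.

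Each of these traces has finitely many possible values. Indeed, through a closed point $x$, choose a curve which is smooth at $x$ and meets an open set over which $A_s$ extends to an abelian scheme. The N\'eron--Ogg--Shafarevich criterion on this curve shows that the trace is that of an abelian variety over the residue field of $x$.

By the semisimplicity and isogeny theorems of Zarhin and Mori (see \cite{Zar14}), the $A_s$ lie in finitely many isogeny classes. So there are finitely many $H(s)$, and finitely many $V(X)$ by the Krull--Schmidt theorem.

It remains to bound the pairings on a fixed $V$. One pairing defines an involution $*$ on $B=\End(V)$. The others correspond to the symmetric elements $u\in B^\times$, modulo $u\mapsto b^*ub$. Every orbit map is a submersion onto the space of symmetric elements, so there is one geometric orbit. It splits into finitely many rational orbits, because $H^1(\Q_p,-)$ is finite for linear algebraic groups.
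\end{proof}

\section{Galois-stable lattices}

\begin{lemma}\label{JZ}
Let a compact group $G$ act continuously, semisimply and by isometries on a quadratic space $Q$ over $\Q_p$. Let $Z$ be the group of $G$-equivariant isometries of $Q$.
\begin{enumerate}
\item The $G$-stable self-dual lattices in $Q$ form finitely many $Z$-orbits.
\item If $Q$ has no non-zero totally isotropic subrepresentation, then $Z$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=\End_G(Q)$, and let $*$ be the adjoint involution.

(1) By the Jordan--Zassenhaus theorem, the $G$-stable lattices form finitely many $B^\times$-orbits. Fix a self-dual one, $\cN$, and put $\mathcal{B}=\End_G(\cN)$. If $a\cN$ is self-dual, then $a^*a$ is a symmetric element of $\mathcal{B}^\times$. The set of such elements is compact, and the orbits of $\mathcal{B}^\times$ on it are open, so there are finitely many orbits. If $a^*a=(bu)^*bu$ with $u\in\mathcal{B}^\times$, then $bua^{-1}$ lies in $Z$ and carries $a\cN$ onto $b\cN$.

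(2) Suppose that $Z$ contains an unbounded sequence. After scaling by powers of $p$, a subsequence converges to some non-zero $x\in B$ with $x^*x=0$. The image of $x$ is totally isotropic.
\end{proof}

In this situation, every totally isotropic subrepresentation $J$ has a \emph{partner}: a totally isotropic subrepresentation $J'$ which pairs perfectly with $J$. To construct one, choose a stable complement $C$ of $J^\perp$. Define $t\colon C\to J$ by $(tc,c')=(c,c')$, and take $J'=(1-t/2)C$.

\begin{prop}\label{count}
Let $X$ be rigidified, and assume that $V=V(X)$ is saturated. Then the $G_K$-stable self-dual lattices in $V_0$ form finitely many $\OO(V)$-orbits if and only if every $G_K$-stable totally isotropic subspace of $V_0$ comes from a summand.
\end{prop}

\begin{proof}
Assume first that there are finitely many orbits. Let $J\neq0$ be stable and totally isotropic, with partner $J'$. Let $z$ act by $p^{-1}$ on $J$, by $p$ on $J'$, and trivially on $(J\oplus J')^\perp$. Put $\cN=\cV(X)_0$. There is a lattice $\cN'$ such that, for infinitely many $j>0$, we have $z^j\cN=g_j\cN'$ with $g_j\in\OO(V)$.

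The maps $k_j\coloneqq z^{-j}g_j|_{V_0}$ carry $\cN'$ onto $\cN$, so a subsequence converges to an invertible map $k$. Also, $p^jz^j$ converges to a projector $e$ onto $J$. Along the subsequence,
\[
p^jg_j|_{V_0}=(p^jz^j)k_j\longrightarrow ek.
\]
The image of $\End(V)$ in $\End(V_0)$ is closed, so $ek$ is induced by some $a\in\End(V)$. By Proposition \ref{ss}, $S=a(V)$ is a direct summand, and $S_0=J$.

For the converse, we first describe the summands of $V$. Write $V=V'\oplus V''$, where $V'$ is the sum of the simple summands of pure slope $0$, and $V''$ is the sum of the others. This decomposition is orthogonal. The part of $V(\Kb)$ of negative slope is an irreducible isocrystal, and so is the part of positive slope. Hence either $V''$ is simple, or $V''=Y\oplus Y'$ with $Y$ and $Y'$ simple, non-isomorphic, totally isotropic and dual to each other. Every summand of $V$ is the sum of a summand of $V'$ and some of the simple summands of $V''$.

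Now assume that all stable totally isotropic subspaces come from summands. Since $V$ is saturated, these summands are defined over $K$. Since $V''_0$ is non-degenerate, we obtain the following.
\begin{itemize}
\item[$(*)$] If $J\subset V_0$ is an irreducible totally isotropic subrepresentation, then either $J\subset V'_0$, or $V''=Y\oplus Y'$ and $J$ is one of $Y_0$ and $Y'_0$.
\end{itemize}

Such a $J$ lies in one of the two spaces $V'_0$ and $V''_0$. Choose a partner $J'$ in the same space, and call the other space $Q$. We claim that
\begin{equation}\label{nohom}
\Hom_{G_K}(J,Q)=\Hom_{G_K}(J',Q)=0.
\end{equation}
Given an equivariant map $u\colon J\to Q$, define $u^*\colon Q\to J'$ by $(u^*y,x)=(y,ux)$ for $x\in J$. Then
\[
\{x+ux-\tfrac12u^*ux\mid x\in J\}
\]
is irreducible and totally isotropic. If $u\neq0$, it lies in neither $V'_0$ nor $V''_0$, which contradicts $(*)$. The same argument applies to $J'$.

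For an irreducible representation $\tau$, let $V_0[\tau]$ be the sum of the isotypic components of $\tau$ and $\tau^\vee$. The distinct spaces $V_0[\tau]$ are orthogonal. So the group $Z$ of equivariant isometries of $V_0$ is the product of the corresponding groups $Z_\tau$. We show that each $Z_\tau$ has a cocompact subgroup which, viewed inside $Z$, is induced by $\OO(V)$. There are three cases.
\begin{enumerate}
\item If $V_0[\tau]$ has no non-zero totally isotropic subrepresentation, then $Z_\tau$ is compact by Lemma \ref{JZ} (2).
\item If it has an irreducible one inside $V'_0$, then $V_0[\tau]\subset V'_0$ by \eqref{nohom}. As $V'$ has pure slope $0$, all of $Z_\tau$ is induced by $\OO(V')$.
\item Otherwise, $(*)$ and \eqref{nohom} give $V_0[\tau]=Y_0\oplus Y'_0$, where $Y_0$ is irreducible and $Z_\tau$ permutes the two summands. So $Z_\tau$ contains, with index at most $2$, the multiplicative group of the division algebra $\End_{G_K}(Y_0)$. The isometry $(p,p^{-1})$ of $Y\oplus Y'$ generates a cocompact subgroup.
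\end{enumerate}
The stabilizer of a lattice is open in $Z$. Hence each $Z$-orbit of lattices is a finite union of $\OO(V)$-orbits, and Lemma \ref{JZ} (1) completes the proof.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{K3 surfaces with a given lattice}

Consider pairs $(M,\cN)$ consisting of a quadratic object and a lattice in $M_0$. Two pairs \emph{have the same type} if they become isometric over a finite extension of $K$. The \emph{type} of a K3 surface $X$ of finite height is that of $(V(X),\cV(X)_0)$.

For an $\F_p$-scheme, the Frobenius of $\Kb$ acts bijectively on the set of $\Kb$-points. We write $x^{(k)}$, with $k\in\Z$, for the resulting action, and speak of \emph{Frobenius orbits}.

The following proposition needs no hypothesis on ramification.

\begin{prop}\label{key}
Let $\Sigma$ be a set of rigidified K3 surfaces over $K$, all of the same type.
\begin{enumerate}
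\item The Kuga--Satake points of the members of $\Sigma$, for all polarizations, lie in finitely many Frobenius orbits of $\widetilde\cS(\Kb)$.
\item The lattices $\Pic(X_{\Kb})$, for $X\in\Sigma$, fall into finitely many isometry classes.
\item For each $d$, the points of $\mathsf{M}_d(K)$ whose surface belongs to $\Sigma$ lie in finitely many Frobenius orbits.
\item The surfaces $X_{\Kb}$, for $X\in\Sigma$, are finite in number up to isomorphism and Frobenius twists.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We proceed in three steps.

\emph{Step 1: the pairs $(M(s),\cM(s)_0)$ have finitely many types.}
Over a large finite extension of $K$, let $T$ be the orthogonal complement of the largest trivial summand of $V(X)$. By \eqref{prim}, $T$ is also the complement of the largest trivial summand of $M(s)$, and
\[
\cT\coloneqq\cV(X)_0\cap T_0=\cM(s)_0\cap T_0.
\]
The type of $(T,\cT)$ does not depend on $X\in\Sigma$. As $\cT$ is primitive in the self-dual lattice $\cM(s)_0$, its complement $\cT^\perp$ has fixed rank and a discriminant group of fixed order. There are finitely many such $\Z_p$-lattices $\cT^\perp$, and each $\cT\oplus\cT^\perp$ has finitely many self-dual overlattices. Since $T^\perp$ is a trivial object, Step 1 follows.

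\emph{Step 2: if $s$ and $s'$ give pairs of the same type, then, after possibly exchanging them, there is a $K$-isogeny $A_{s'}\to A_s^{(k)}$ of degree prime to $p$, for some $k\geq0$.}
Choose an isometry of the pairs over a finite extension $E/K$. By Lemma \ref{HN}, it carries $\varphi^k\cM(s)$ onto $\cM(s')$ for some $k$, and by symmetry we may take $k\geq0$. Replacing $s$ by $s^{(k)}$, as in Remark \ref{frob}, we may assume that $k=0$.

Let $\chi\subset\underline{\Hom}(H(s),H(s'))$ be the subobject of maps which commute with $C(\la)$ and intertwine the actions of $M(s)\simeq M(s')$. The algebra $C(\la)\otimes W$ is Azumaya, since $\la$ is unimodular of even rank. By Theorem \ref{KS} (2), this algebra and $C(\cM(s))$ together generate the full endomorphism ring of the $W$-module $H^1_{\cris}(A_{s,\Kb}/W)$. The same holds for $s'$. By Morita theory, $\chi$ has rank one, and the integral elements of $\chi(\Kb)$ are the $W$-multiples of an isomorphism between these two $W$-modules. In particular, $H(s')\simeq H(s)\otimes\chi$.

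The objects $H(s)$ and $H(s')$ have the same determinant, so $\chi$ has finite order. After enlarging $E$, we may assume that $\chi$ is trivial. A suitably scaled trivialization is then an isomorphism $H(s)\simeq H(s')$ over $E$ which identifies the Dieudonn\'e modules over $\Kb$.

By the full faithfulness of Dieudonn\'e theory and \cite[Theorem 2.6]{dJ98},
\[
\Hom_E(A_{s'},A_s)\otimes\Q_p\simeq\Hom_{\Isoc(E)}(H(s),H(s')).
\]
A homomorphism which kills the $p$-torsion is divisible by $p$. So our isomorphism lies in $\Hom_E(A_{s'},A_s)\otimes\Z_p$. Any homomorphism congruent to it modulo $p$ is an isogeny of degree prime to $p$. This isogeny is defined over $K$, because both varieties have rational $n$-torsion (\cite{Sil92}).

\emph{Step 3.}
Fix one point $s_0$ for each type in Step 1. By \cite{Zar14}, only finitely many abelian varieties $B$ over $K$ are related to one of the $A_{s_0}$ by a $K$-isogeny of degree prime to $p$. Frobenius twisting is a bijection on subgroup schemes of order prime to $p$. So, by Step 2, the Frobenius orbit of each $s$ contains a point of $\widetilde\cS(\Kb)$ whose abelian variety is one of the $B_{\Kb}$. Each $B_{\Kb}$ has finitely many polarizations of given degree up to automorphisms (\cite{NN81}). By Theorem \ref{KS} (1), there are finitely many such points.

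(2) For $\ell\neq p$, the lattice $\Pic(X_{\Kb})\otimes\Z_\ell$ is primitive in the self-dual lattice $H^2_{\et}(X_{\Kb},\Z_\ell(1))$. By \eqref{kummer}, the same holds at $p$ with $\cV(X)_0$. By Theorem \ref{KS} (3) and (4), the orthogonal complements of these sublattices are the complements of $L(A_{s,\Kb})$ in $\la_\ell$ and in $\cM(s)_0$. Thus the absolute value of the discriminant of $\Pic(X_{\Kb})$ is determined by $s$. It does not change under Frobenius twisting, so it is bounded by (1). There are only finitely many lattices of bounded rank and discriminant.

(3) This follows from (1), since $\mathsf{M}_d\to\cS$ is quasi-finite and defined over $\F_p$.

(4) In each lattice from (2), fix a primitive class of positive self-intersection which is orthogonal to no $(-2)$-class. Up to sign, a Weyl translate of this class is ample. So every $X\in\Sigma$ has a primitive polarization of bounded degree. Now apply Lemma \ref{level} and (3).
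\end{proof}

\subsection{Proof of Theorem \ref{mainA}}

The relation in the theorem is an equivalence relation which depends only on the surfaces over $\Kb$. We have to show that it has finitely many classes on $\Shaf(K,R)$. By Lemma \ref{tame}, we may enlarge $K$ and $R$ so that all the given surfaces of finite height become rigidified.

By Proposition \ref{finV}, it is enough to treat those $X$ for which $V(X)$ is isometric to a fixed object $V$. Fix one $G_K$-stable self-dual lattice $\cN\subset V_0$. Proposition \ref{realize} shows that each such $X$ is equivalent to a rigidified surface of type $(V,\cN)$. By Proposition \ref{key} (4), these surfaces form finitely many classes.

The supersingular surfaces form at most one class. Indeed, they have $\rho=22$ (\cite{MP15}), and the quadratic isocrystal $H^2_{\cris}(X_{\Kb}/W)[1/p]$ is the same for all of them (\cite{Ogu79}). It has no slope $<1$. So Theorem \ref{BY} (1) gives a $p$-primary derived isogeny between $X_{\Kb}$ and a surface of Artin invariant $1$, and that surface is unique (\cite[Corollary 7.14]{Ogu79}). \qed

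\subsection{Proof of Theorem \ref{mainB}}

(1) By Lemma \ref{tame} and Proposition \ref{finV}, there is a finite normal extension $K'/K$ over which all members of $\Shaf(K,R)$ of finite height are rigidified and give finitely many objects $V(X)$. Enlarging $K'$, we may assume that these objects are saturated. By Proposition \ref{count}, the non-exceptional members have finitely many types. So Proposition \ref{key} applies to them over $K'$.

We claim that they have primitive polarizations of bounded degree which are defined over $K$. There are finitely many lattices $L=\Pic(X_{\Kb})$. For each, there are finitely many conjugacy classes of finite subgroups $G\subset\OO(L)$, and we take $G$ to be the image of $G_K$. The ample cone is a $G$-stable Weyl chamber. Two $G$-stable chambers in the same positive cone are related by a unique element of the Weyl group, which therefore commutes with $G$. Hence there are finitely many triples consisting of $L$, $G$ and the ample cone. Choosing a primitive invariant ample class in each triple proves the claim.

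Equip each $X$ with such a polarization $\xi$. By Proposition \ref{key} (3), the pairs $(X,\xi)$ lie in finitely many Frobenius orbits of isomorphism classes over $K'^{\perf}$. A polarized K3 surface has a finite automorphism group. So it has finitely many forms with respect to the finite Galois extension $K'^{\perf}/K^{\perf}$, and there are finitely many Frobenius orbits over $K^{\perf}$ as well. K3 surfaces have no non-zero vector fields, so their isomorphism schemes are unramified. Thus any $K^{\perf}$-isomorphism between surfaces over $K$ is defined over $K$.

Fix one orbit $\{(X,\xi)^{(k)}\mid k\in\Z\}$, and consider the set of those $k$ which occur among our pairs. If it has a least element, then all our pairs in the orbit are non-negative twists of one of them. Otherwise, the moduli point of $(X,\xi)$ in $\mathsf{M}_d(K')$ is defined over $\bigcap_kK'^{p^k}$, which is a finite field. The orbit is then finite over $K'^{\perf}$, and hence over $K^{\perf}$. This proves (1).

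(2) Suppose first that $X$ has finite height. Choose $E$ so that $X_E$ is rigidified, $V=V(X_E)$ is saturated, and $G_E$ stabilizes a totally isotropic subspace which does not come from a summand. By Proposition \ref{count}, there are $G_E$-stable self-dual lattices $\cN_1,\cN_2,\dots$ in distinct $\OO(V)$-orbits. Let $Y_i$ be the surface attached to $\cN_i$ by Proposition \ref{realize}.

Suppose that $Y_i^{(a)}\simeq Y_j^{(b)}$ over $\Kb$. Such an isomorphism is defined over a finite extension of $E$. By Remark \ref{frob}, the pairs $(V,\cN_i)$ and $(V,\cN_j)$ then have the same type. As $V$ is saturated, this forces $i=j$.

Suppose now that $X$ is supersingular. Then $H^2_{\et}(X_{\Kb},\Q_\ell(1))$ becomes trivial over a finite extension. The Kummer surfaces of the Moret-Bailly pencil form a smooth polarized family of supersingular K3 surfaces $Z_t$ over $\mathbb{P}^1_{\F_q}$ (\cite{MB81}, \cite[Section 7]{Ogu79}). Its moduli map is not constant, since the Artin invariant varies. Enlarging $q$, we may assume that all divisor classes of the generic fiber are defined over $\F_q(t)$.

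Take $E\supset\F_q$ large, and $u\in E$ transcendental over $\F_p$. For each $m$ prime to $p$, the surface $Z_{u^m}$ over $E$ has the required Galois representations. Fix a projective embedding of the coarse moduli space over $\F_p$. It defines a height on $\overline{\F_p(u)}$-points, which Frobenius multiplies by $p$. The moduli point of $Z_{u^m}$ has height $cm$, for a constant $c>0$. A K3 surface has finitely many polarizations of given degree up to automorphisms (\cite{LM18}). So the Frobenius twists of one surface account for heights in only finitely many cosets of $p^{\Z}$, and hence for finitely many $m$. A subsequence of the $Z_{u^m}$ is therefore as required. \qed

\section{Corollaries}

\subsection{A criterion in terms of the Brauer group}

For $X$ of finite height, \eqref{kummer} gives an orthogonal decomposition
\[
V(X)_0=(\Pic(X_{\Kb})\otimes\Q_p)\oplus V_p\Br(X_{\Kb}),
\]
in which the second summand has dimension $22-2h-\rho$.

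\begin{corollary}\label{corpos}
Let $X$ have finite height. Assume that no open subgroup of $G_K$ fixes a non-zero vector of $V_p\Br(X_{\Kb})$, or stabilizes a non-zero totally isotropic subspace of it. Then $X$ is not exceptional. This applies if $V_p\Br(X_{\Kb})$ is zero, or has dimension at least $2$ and is irreducible under every open subgroup.
\end{corollary}

\begin{proof}
Let $J\subset V(X)_0$ be totally isotropic and stable under $G_E$, where we may assume that $X_E$ is rigidified. By Proposition \ref{ss} and the first hypothesis, the two summands above have no common constituent. So $J$ is the sum of its intersections with them. By the second hypothesis, $J\subset\Pic(X_{\Kb})\otimes\Q_p$. Divisor classes span a trivial direct summand of $V(X_E)$, so $J$ comes from a summand.
\end{proof}

\subsection{Unbounded Picard lattices}

\begin{corollary}\label{corneg}
Let $X$ have finite height $h$, with $\rho=21-2h$. Then $X$ is exceptional. Moreover, there are K3 surfaces $Y_j$ over one finite extension of $K$, with the same $\ell$-adic representations as $X$, whose geometric Picard lattices have rank $\rho$ and discriminants of unbounded $p$-adic valuation.
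\end{corollary}

\begin{proof}
Put $V=V(X)$. The space $V_p\Br(X_{\Kb})$ is a non-degenerate line $\Q_pb$, on which $G_K$ acts by signs. After a finite extension, $X$ is rigidified, $V$ is saturated, and $G_K$ acts trivially on $V_0$.

We first show that $V_0$ is isotropic. If $h\leq9$, this holds because $V_0$ has dimension at least $4$ and contains a self-dual lattice. For $h=10$, we compute the Gram determinant modulo squares, using a Kuga--Satake point $s$. The invariant tensor $\det\la$ gives a $\varphi$-fixed generator of $\det M(s)$ of square $1$ (\cite{Kis10}). A pair of dual bases of $M_-$ and $M_+$ gives a $\varphi$-fixed generator of $\det(M_-\oplus M_+)$ of square $(-1)^h$. So $M(s)_0$ has determinant $(-1)^h$. By \eqref{prim}, $P_0$ has determinant $(-1)^h2d$, and $V_0$ has determinant $(-1)^{h+1}$. For $h=10$, it is therefore a hyperbolic plane.

The isotropic lines thus span $V_0$, and we can choose one, $J$, with $(J,b)\neq0$. Take a partner $J'$, and define $z$ as in the proof of Proposition \ref{count}. Let $Y_j$ be the surface attached by Proposition \ref{realize} to $\cN_j=z^j\cV(X)_0$.

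The vector $b$ has a non-zero component in $J'$, which $z^{-j}$ multiplies by $p^{-j}$. So there is a constant $c$ such that
\[
\cN_j\cap\Q_pb=p^{j+c}\,\Z_pb
\]
for all large $j$. This is the orthogonal complement of $\Pic(Y_{j,\Kb})\otimes\Z_p$ in the self-dual lattice $\cN_j$. Hence the discriminant of $\Pic(Y_{j,\Kb})$ has valuation $2j+O(1)$.

By Proposition \ref{key} (2), the $\cN_j$ lie in infinitely many $\OO(V)$-orbits. By Proposition \ref{count}, $X$ is exceptional.
\end{proof}

\begin{remark}
The generic points of the height $10$ stratum in the moduli space of polarized K3 surfaces have $\rho=1$ (see \cite{vdGK00}). Applied to them, Corollary \ref{corneg} gives K3 surfaces of Picard number one and unbounded degree inside a single set $\Shaf(K,R)$. In characteristic $0$, this is ruled out by \cite[Theorem 1.0.1]{Tak20}.
\end{remark}

\end{document}
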